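\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[british]{babel}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\pE}{p_{\mathrm{E}}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\up}[1]{\langle #1\rangle}

\title{Spanning subgraphs of random graphs: sharp thresholds and fractional powers of the logarithm}
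\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Espuny D\'iaz and Person showed that a polynomial gain over $q$-spreadness forces the threshold of a bounded-degree graph to be $O(q)$.
We prove that a logarithmic gain suffices, which is best possible.
This follows from a theorem on general set systems which loses only a factor $1+o(1)$ when the gain is slightly larger.
As applications, we determine the order of the threshold of every vertex-transitive graph of bounded degree, and the sharp threshold of overlapping spanning $K_r$-cycles and of all $d$-regular graphs without small sets of edge boundary at most~$d$.
We also prove the remaining case of the conjecture of Johansson, Kahn and Vu on the threshold for $H$-factors.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A basic problem about $G(n,p)$ is to decide when it contains a given graph $F$ on at most $n$ vertices.
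Let $p_c(F)$ be the value of $p$ for which this has probability $1/2$.
We call $q$ a \emph{sharp threshold} for $F$ if, for every fixed $\eps>0$, a.a.s.\ $F\subseteq G(n,(1+\eps)q)$ and $F\not\subseteq G(n,(1-\eps)q)$.
Writing $N(I,F)$ for the number of copies of $I$ in $F$, the first moment method shows that $p_c(F)\ge\pE(F)/2$, where
\[
\pE(F)\coloneqq\max\{N(I,K_n)^{-1/e(I)}: I\subseteq F,\ e(I)\ge1\}.
\]

The theorems of Frankston, Kahn, Narayanan and Park~\cite{FKNP} and of Park and Pham~\cite{PP} locate every threshold up to a logarithmic factor.
In particular, $p_c(F)=O(\pE(F)\log n)$ if $F$ has bounded degree (see~\cite{Tran}; a proof for all graphs appeared recently in~\cite{OAI}).
The true loss may be $\log n$, as for Hamilton cycles.
It may also be a fractional power of $\log n$, as Johansson, Kahn and Vu~\cite{JKV} proved for $K_r$-factors, or there may be no loss at all.

Riordan~\cite{Ri00} gave a general condition under which no logarithm is needed, and Kahn, Narayanan and Park~\cite{KNP} removed it for the square of a Hamilton cycle.
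Espuny D\'iaz and Person~\cite{EP} turned the latter argument into a general theorem.
If $F$ has bounded degree and $k$ edges, then $p_c(F)=O(q)$ provided that the copies of $F$ are \emph{superspread}: a graph $I$ lies in at most a $q^{e(I)}$ fraction of them, and in at most a $q^{e(I)}k^{-\alpha c}$ fraction if it has $c$ components and at most $\delta k$ edges, where $\alpha,\delta>0$ are fixed.
Further results of this kind are due to Spiro~\cite{Spiro} and to Chen, Han and Luo~\cite{CHL}.
Zhukovskii~\cite{Zhu} proved that $p_c(F)=\Theta(n^{-2/d})$ for spanning $d$-regular graphs in which all sets of between $3$ and $\eps\log n$ vertices have edge boundary at least $d+1$.
He obtained the sharp threshold when, in addition, $F$ has stronger expansion and few automorphisms, or has a cyclic structure.
This includes all powers of Hamilton cycles (see also~\cite{MPPS}).

In this paper we find the optimal form of the theorem of Espuny D\'iaz and Person.
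Our first result replaces their factor $k^{-\alpha}$ by $1/\log(2k)$.

\begin{theorem}\label{thm:bounded}
For every $\Delta$ there is $C$ such that every graph $F$ with at most $n$ vertices, $k\ge1$ edges and maximum degree at most $\Delta$ satisfies
\begin{equation}\label{eq:bounded}
\frac1C\max_H\left(\frac{N(H,F)}{n^{v(H)}}\right)^{1/e(H)}\le p_c(F)\le C\max_H\left(\frac{N(H,F)\log(2k)}{n^{v(H)}}\right)^{1/e(H)},
\end{equation}
where $H$ ranges over the connected subgraphs of $F$ with at least one edge.
If $F$ has $n$ vertices, all of which lie in copies of one graph $H$ attaining the second maximum, then the upper bound is tight up to a factor depending only on $\Delta$.
\end{theorem}

The ratio $N(H,F)/n^{v(H)}$ is at most the fraction of copies of $F$ which contain a given copy of $H$, so the upper bound is $O(q)$ for superspread graphs.
By the last assertion, the logarithm cannot be replaced by any smaller function.
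It also shows that, for every vertex-transitive graph $F$ of bounded degree on $n$ vertices,
\[
p_c(F)=\Theta\Big(\max_H\big(n^{1-v(H)}\log n\big)^{1/e(H)}\Big).
\]

Next we turn to the leading constant.
For regular graphs, the additional assumptions of~\cite{Zhu} are not needed, and only very small sets have to be checked.

\begin{theorem}\label{thm:regular}
Let $d\ge3$ be fixed and let $L=L(n)\to\infty$.
Let $F$ be a $d$-regular graph on $n$ vertices in which every set of between $2$ and $L\log\log n$ vertices sends at least $d+1$ edges to its complement.
Then $\pE(F)$ is a sharp threshold for $F$.
\end{theorem}

Here $d+1$ cannot be replaced by $d$, as observed in~\cite{Zhu}.
The scale $\log\log n$ is the one beyond which the factor $(\log n)^{1/e(H)}$ in~\eqref{eq:bounded} tends to~$1$.

Our method also applies to irregular graphs.
For $(r-s)\mid n$, the \emph{$s$-overlapping $K_r$-cycle} $K_{r,s,n}$ is the graph on $\ZZ_n$ formed by the cliques on the intervals $[i(r-s),i(r-s)+r-1]$.
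The order of its threshold was found by Frieze~\cite{Frieze} for $s=1$ and in~\cite{Ri00,KNP,EP} for $s\ge2$.

\begin{theorem}\label{thm:cycles}
Let $r>s\ge2$ be fixed, let $b\coloneqq r-s$, let $c\in[0,b-1]$ be the residue of $s$ modulo~$b$, and let $a\coloneqq(c!\,(b-c)!)^{1/b}$.
For $b\mid n$, the function $(\ee a/n)^{2/(r+s-1)}$ is a sharp threshold for $K_{r,s,n}$.
\end{theorem}

Finally, we consider $H$-factors for a fixed graph $H$ with at least one edge.
Let $m_1(H)$ be the maximum of $e(J)/(v(J)-1)$ over all $J\subseteq H$ with $v(J)\ge2$.
Let $\ell(H)$ be the least $\ell$ such that every vertex of $H$ lies in a subgraph which attains this maximum and has at most $\ell$ edges, with $\ell(H)=\infty$ if there is no such~$\ell$.

\begin{theorem}\label{thm:factors}
For $v(H)\mid n$, the threshold for an $H$-factor is $\Theta\big(n^{-1/m_1(H)}(\log n)^{1/\ell(H)}\big)$.
\end{theorem}

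This was conjectured by Johansson, Kahn and Vu~\cite[Conjecture~1.1]{JKV}, who proved it for strictly $1$-balanced $H$ (see~\cite{Ri22,BHKMP} for the sharp threshold in that case).
Gerke and McDowell~\cite{GM} proved it when $\ell(H)=\infty$.
We prove it whenever $\ell(H)<\infty$, without using the results of~\cite{JKV}.

All four theorems are consequences of one general result, Theorem~\ref{thm:main}, which we state and prove in Section~\ref{sec:general}.
The applications are in Section~\ref{sec:applications}.
Section~\ref{sec:conclude} describes what is left open, and the Appendix contains the proofs of two auxiliary lemmas.

\section{A general theorem for thresholds}\label{sec:general}

All logarithms are natural.
Let $X$ be a finite set, and let $X_p$ contain each of its elements independently with probability $p$ (with $X_p=X$ if $p\ge1$).
Let $\cF$ be a family of subsets of $X$ of size at most $k$, where $k\ge1$, and let $\mu$ be a probability measure on $\cF$.
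We write $\mu\up I$ for the probability that $I\subseteq S$ when $S\sim\mu$.
For $q>0$ and $A\subseteq X$, set
\[
Z_q(A)\coloneqq\sum_{I\subseteq A}\mu\up I\,q^{-|I|}=\EE\big[(1+1/q)^{|S\cap A|}\big].
\]
This is a localised version of the sum which appears in the second moment method.
We only need to bound it for sets $A$ which resemble members of $\cF$.

\begin{definition}
Let $\theta\ge1$.
A set $A\subseteq X$ is a \emph{$\theta$-core} if there is a random member $S'$ of $\cF$, with any distribution, such that $\PP[x\notin S']\le\ee^{-\theta}$ for all $x\in A$.
For $q,K>0$, the measure $\mu$ is \emph{$(q,K,\theta)$-diffuse} if $Z_q(A)\le\ee^{|A|/K}$ for every $\theta$-core $A$.
\end{definition}

By linearity of expectation, a $\theta$-core $A$ has at most $2k$ elements, and it has maximum degree at most $2\Delta$ if the members of $\cF$ are graphs of maximum degree at most $\Delta$.
By the union bound, any fewer than $\ee^\theta$ elements of $A$ lie in a common member of $\cF$.

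\begin{theorem}\label{thm:main}
Let $0<\eps\le1$ and $p=\ee^{2\eps}q$.
If $\mu$ is $(q,K,\theta)$-diffuse, then
\[
\PP[X_p\text{ contains no member of }\cF]\le6k\exp\left(-\frac{\eps^2K}{24\,\theta}\right).
\]
\end{theorem}

Thus, for fixed $\theta$, the threshold is $O(q)$ when $K$ is a large multiple of $\log k$, and at most $(1+o(1))q$ when $K/\log k\to\infty$.
A $q$-spread measure is $(Kq,K,1)$-diffuse for every $K$, so the theorem contains the spread theorem of~\cite{FKNP}.
The order $\log k$ is necessary.
Indeed, the uniform measure on the transversals of $k$ disjoint $m$-sets is $(K/m,K,\theta)$-diffuse for all $K$ and $\theta$, and for large $m$ its threshold has order $(\log k)/m$.

The proof belongs to the family of fragmentation arguments~\cite{ALWZ,FKNP,KNP}.
It borrows from Park and Pham~\cite{PP} the idea of choosing an extremal fragment $T$, so that $T$ can almost be recovered from its union with the random set, and it is influenced by the planting viewpoint of~\cite{MNSZ}.
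In those arguments each round uses a fresh random set, and this loses a factor equal to the number of rounds.
Here every round reuses the whole random set and raises its density only by a factor $1+O(\theta/(\eps K))$.
(A related reuse of randomness is the subject of a coupling conjecture of Tran~\cite{Tran}.)
To make this possible, we choose fragments which are robust under random deletions, and we measure progress by relative entropy.

Let $\cU$ be the family of all subsets of $X$ which contain a member of $\cF$, and fix $\delta\in(0,1/2]$.
The \emph{thinning} of $Y\subseteq X$ is obtained by deleting each element of $Y$ independently with probability $\delta$.
Let $\rho(Y)$ be the probability that it belongs to $\cU$, and let $\varphi(Y)\coloneqq-\log\rho(Y)$.
Note that $\varphi(Y)<\infty$ exactly when $Y\in\cU$.
For such $Y$, define
\[
A(Y)\coloneqq\{x\in Y:\varphi(Y\setminus\{x\})\ge\varphi(Y)+\theta\}.
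\]
For a random set $G$ with law $Q$, we write $\KL(G\,\|\,X_p)\coloneqq\EE\log(Q(G)/P(G))\ge0$, where $P$ is the law of $X_p$.
The next three lemmas bound $|A|$ in terms of $\varphi$, relative entropy in terms of $|A|$, and $\varphi$ in terms of relative entropy.

\begin{lemma}\label{lem:core}
For every $Y\in\cU$, the set $A(Y)$ is a $\theta$-core and $|A(Y)|\le4\varphi(Y)/\delta$.
\end{lemma}

\begin{proof}
Let $R$ be the thinning of $Y$ conditioned to lie in $\cU$, and let $S'\subseteq R$ be a member of $\cF$.
For $x\in A(Y)$ we have
\[
\PP[x\notin S']\le\PP[R\setminus\{x\}\in\cU]=\rho(Y\setminus\{x\})/\rho(Y)\le\ee^{-\theta},
\]
so $A(Y)$ is a $\theta$-core.
Similarly, $a_x\coloneqq\PP[x\notin R]=\delta\rho(Y\setminus\{x\})/\rho(Y)\le\delta/\ee$.

The relative entropy of $R$ with respect to the unconditioned thinning equals $\varphi(Y)$.
Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals.
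Each $x\in A(Y)$ contributes
\[
a_x\log\frac{a_x}{\delta}+(1-a_x)\log\frac{1-a_x}{1-\delta}\ge a_x\log\frac{a_x}\delta+\delta-a_x\ge\Big(1-\frac2\ee\Big)\delta\ge\frac\delta4
\]
to this sum, because the second expression is decreasing in $a_x$ on $[0,\delta]$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\mu$ be $(q,K,\theta)$-diffuse and let $\ee^\eps q\le p<1$.
Let $S\sim\mu$ and $W\sim X_p$ be independent.
Suppose that $T\subseteq S\setminus W$ is a function of $(S,W)$ such that $G\coloneqq W\cup T$ always satisfies $G\in\cU$ and $T\subseteq A(G)$.
Then
\[
\KL(G\,\|\,X_p)+\eps\,\EE|T|\le\EE|A(G)|/K.
\]
\end{lemma}

\begin{proof}
Let $P$ and $Q$ be the laws of $W$ and $G$.
For $I\subseteq Y$,
\[
\PP[G=Y,\,T=I]\le P(Y\setminus I)\,\mu\up I\le P(Y)\,\mu\up I\,(\ee^\eps q)^{-|I|}.
\]
Consequently,
\[
\EE\left[\frac{Q(G)}{P(G)}\cdot\frac{\ee^{\eps|T|}}{Z_q(A(G))}\right]\le\sum_{Y\in\cU}\frac{Q(Y)}{Z_q(A(Y))}\sum_{I\subseteq A(Y)}\mu\up I\,q^{-|I|}=1.
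\]
By Jensen's inequality, $\KL(G\,\|\,X_p)+\eps\,\EE|T|\le\EE\log Z_q(A(G))$.
Now use that $A(G)$ is a $\theta$-core.
\end{proof}

\begin{lemma}\label{lem:sprinkle}
Let $0<p<1-\delta$, and let $W'\sim X_r$, where $(1-p)(1-r)=1-p/(1-\delta)$.
If $G$ is a random member of $\cU$ independent of $W'$, then $\EE\,\varphi(G\cup W')\le\KL(G\,\|\,X_p)$.
\end{lemma}

\begin{proof}
Let $W\sim X_p$ be independent of $W'$, and let $P$ and $Q$ be the laws of $W$ and $G$.
Given $W\cup W'$, the set $W$ is distributed as the thinning of $W\cup W'$.
Hence, reading $0/0$ as $0$,
\[
\EE\left[\frac{P(G)}{Q(G)}\cdot\frac1{\rho(G\cup W')}\right]\le\EE\left[\frac{\mathbf 1[W\in\cU]}{\rho(W\cup W')}\right]\le1.
\]
The lemma follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\delta\coloneqq12\theta/(\eps K)$.
We may assume that $\ee^{2\eps}q<1$, and that $\delta\le\eps/2$, as otherwise the claimed bound exceeds $1$.
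Let $t\coloneqq\lfloor\eps/(2\delta)\rfloor$ and $p_j\coloneqq\ee^\eps q(1-\delta)^{-j}$ for $0\le j\le t$, so that $p_t\le\ee^{2\eps}q$.
Construct $W_0\subseteq\dots\subseteq W_t$ with $W_j\sim X_{p_j}$ by adding an independent random set in each step, and let $S\sim\mu$ be independent of these sets.

Let $T_j$ be a set which minimises $\varphi(W_j\cup T)+\theta|T|$ over all $T\subseteq S$, with ties broken by a fixed rule.
Put $G_j\coloneqq W_j\cup T_j$ and
\[
\Psi_j\coloneqq\EE\big[\varphi(G_j)+\theta|T_j|\big].
\]
The choice $T=S$ shows that the minimum is at most $-k\log(1-\delta)+\theta k\le2\theta k$.
In particular, $G_j\in\cU$ and $\Psi_0\le2\theta k$.
Comparing $T_j$ with $T_j\setminus\{x\}$ for $x\in T_j$, we see that $T_j\cap W_j=\varnothing$ and $T_j\subseteq A(G_j)$.

The set $T_j$ is a candidate in the minimisation which defines $T_{j+1}$.
Applying Lemmas~\ref{lem:sprinkle}, \ref{lem:count} and~\ref{lem:core} in this order, and using that $\theta\ge\eps$, we obtain
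\begin{align*}
\Psi_{j+1}&\le\EE\,\varphi(W_{j+1}\cup T_j)+\theta\,\EE|T_j|\le\KL(G_j\,\|\,X_{p_j})+\theta\,\EE|T_j|\\
&\le\frac{\theta}{\eps K}\,\EE|A(G_j)|\le\frac{4\theta}{\eps\delta K}\,\Psi_j=\frac{\Psi_j}3.
\end{align*}
If $W_t\notin\cU$, then $T_t\ne\varnothing$.
Therefore $\PP[W_t\notin\cU]\le\Psi_t/\theta\le2k\,3^{-t}$, and $t\ge\eps^2K/(24\theta)-1$.
\end{proof}

At the price of a larger $\theta$, it is enough to bound $Z_q$ on subsets of members of $\cF$.
The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:members}
Let $0<\eps,q\le1$ and $\theta\coloneqq\log(4\eps^{-1}\log(3k/q))$.
If $Z_q(B)\le\ee^{|B|/K}$ whenever $B$ is contained in a member of $\cF$, then $\mu$ is $(\ee^\eps q,K/2,\theta)$-diffuse.
\end{lemma}

\section{Applications of Theorem~\ref{thm:main}}\label{sec:applications}

From now on $X=E(K_n)$, and we identify edge sets with graphs without isolated vertices.
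We write $\emb(H,F)=\aut(H)N(H,F)$ for the number of embeddings of $H$ into $F$.
For $H\subseteq F$, let $\partial H$ be the number of edges of $F$ which meet $V(H)$ but are not edges of $H$.
Except in Section~\ref{sec:factors}, $\mu$ is the uniform measure on the copies of $F$ in $K_n$.
If $I$ has components $H_1,\dots,H_m$, then, since $(n)_v\ge(n/\ee)^v$,
\begin{equation}\label{eq:mu}
\mu\up I=\frac{N(I,F)}{N(I,K_n)}=\frac{\emb(I,F)}{(n)_{v(I)}}\le\prod_{i=1}^m\emb(H_i,F)\Big(\frac\ee n\Big)^{v(H_i)}.
\end{equation}
Moreover, if some weights $z(H)\ge0$ satisfy $\mu\up I\,q^{-e(I)}\le\prod_iz(H_i)$ for all $I\subseteq A$, then
\begin{equation}\label{eq:polymer}
Z_q(A)\le\exp\Big(\sum_{H\subseteq A\text{ connected}}z(H)\Big).
\end{equation}

We need a few standard counts.
Let $F$ have maximum degree at most $\Delta$, and let $H$ be connected with $j\ge1$ edges and $v\le j+1$ vertices.
Embedding $H$ along a spanning tree gives $\emb(H,F)\le v(F)\Delta^j$ and $\aut(H)\le(2\Delta)^j$.
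A connected subgraph $H\subseteq F$ can be \emph{explored} from one of its vertices: we repeatedly take the first unexamined edge of $F$ which meets the part found so far, and ask whether it belongs to $H$.
The answers determine $H$.
Exactly $j$ of them are positive and $\partial H$ are negative, and there are at most $2\Delta j$ in total.
Hence a given vertex lies in at most $4^{\Delta j}$ connected subgraphs with $j$ edges, and at most $\binom{j+b+1}{b}$ of these have $\partial H\le b$.

We also use a packing observation of Dubroff, Kahn and Park~\cite{DKP}.
Let $t$ be the largest number of vertex-disjoint copies of $H$ in $F$, let $tH$ be their union, and suppose that no vertex of $F$ lies in more than $M$ copies of $H$.
Then
\begin{equation}\label{eq:packing}
N(H,F)\le tvM\qquad\text{and}\qquad N(tH,K_n)\le\frac{n^{tv}}{t!\aut(H)^t}\le\left(\frac{\ee\,n^v}{t\aut(H)}\right)^t.
\end{equation}

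\subsection{Graphs of bounded degree}

For a graph $J$, put $\lambda(J)\coloneqq n^{v(J)-1}p^{e(J)}$.
The next lemma, also proved in the Appendix, is the source of the logarithms in our lower bounds.

\begin{lemma}\label{lem:uncovered}
Let $p\le1/2$, and let $\cH$ be a set of $O(1)$ connected graphs, each with between $1$ and $\log\log n$ edges.
Suppose that $\sum_{H\in\cH}v(H)\lambda(H)\le(\log n)/10$, and that $\lambda(J)\ge n^{-1/10}$ for every connected subgraph $J$ of a member of $\cH$.
Then a.a.s.\ some vertex of $G(n,p)$ lies in no copy of a member of $\cH$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $p^*$ be the second maximum in~\eqref{eq:bounded}, and let $q\coloneqq C'p^*$ for a large $C'=C'(\Delta)$.
By~\eqref{eq:mu}, we may apply~\eqref{eq:polymer} with $z(H)=(2\ee^2\Delta/C')^{e(H)}/\log(2k)$.
A $1$-core $A$ has maximum degree at most $2\Delta$, so it has at most $2|A|\,4^{2\Delta j}$ connected subgraphs with $j$ edges.
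Thus $\mu$ is $(q,120\log(2k),1)$-diffuse if $C'$ is large enough.
By Theorem~\ref{thm:main}, $G(n,\ee^2q)$ contains $F$ with probability at least $1-3(2k)^{-4}$.
This proves the upper bound.

For the lower bound, let $H\subseteq F$ be connected with $v$ vertices and $j$ edges.
At $p=p_c(F)$, the expected number of copies of $tH$ is at least $1/2$.
So~\eqref{eq:packing} gives $n^vp^j\ge t/(2\ee)\ge N(H,F)/(2\ee v4^{\Delta j})$, as required.

For the last assertion, we may assume that $n$ is large.
Let $H$ be the graph in the statement, again with $v$ vertices and $j$ edges.
If $j\ge\log\log n$, then the two maxima in~\eqref{eq:bounded} have the same order, so assume that $j<\log\log n$.
Let $p\coloneqq cp^*$ for a small $c=c(\Delta)>0$.
Since $N(H,F)\le n4^{\Delta j}$, we have $p\le1/2$ and $v\lambda(H)\le(\log n)/10$.
On the other hand, $N(H,F)\ge n/v$, and a copy of a connected graph $J\subseteq H$ lies in at most $4^{\Delta j}=n^{o(1)}$ copies of $H$ in $F$.
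Hence $N(J,F)\ge n^{1-o(1)}$, and the definition of $p^*$ yields $\lambda(J)\ge n^{-o(1)}$.
By Lemma~\ref{lem:uncovered}, a.a.s.\ $F\not\subseteq G(n,p)$.
\end{proof}

\subsection{Sharp thresholds}

We first prove a criterion which does not assume regularity.

\begin{theorem}\label{thm:sharp}
Let $F=F(n)\subseteq K_n$ have bounded maximum degree, let $q\coloneqq\pE(F)$, and let $L=L(n)\to\infty$.
Call a connected subgraph $H\subseteq F$ with $e(H)\ge1$ \emph{critical} if
\[
n^{v(H)-1}q^{e(H)}<L^{e(H)}\log^2n.
\]
If every critical $H$ satisfies $e(H)\ge L\log\log n$ and $\partial H\le e(H)/L$, then $q$ is a sharp threshold for $F$.
\end{theorem}

\begin{proof}
Fix a small $\eps>0$, let $\Delta$ bound the degrees of $F$, and let $n$ be large.
Let $I$ attain the maximum which defines $q$.
If $e(I)$ were bounded along a subsequence, then no component of $I$ would be critical, and $N(I,K_n)q^{e(I)}$ would tend to infinity instead of being $1$.
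So $e(I)\to\infty$, and the expected number of copies of $I$ in $G(n,(1-\eps)q)$ is $(1-\eps)^{e(I)}=o(1)$.

We turn to the upper bound.
Every copy in $F$ of a critical graph is critical.
Since $L\to\infty$, we have $\binom{j+b+1}{b}\le\ee^{\eps j}$ for all $j\ge1$ and $b\le j/L$.
So each vertex lies in at most $\ee^{\eps j}$ critical subgraphs with $j$ edges.

We claim that, if all components of $I\subseteq F$ are critical, then
\begin{equation}\label{eq:critical}
\mu\up I\le(\ee^{3\eps}q)^{e(I)}.
\end{equation}
Suppose first that $v(I)\le\eps n/4$, so that $(n)_{v(I)}\ge n^{v(I)}\ee^{-\eps e(I)}$.
Consider a component $H$ with $v$ vertices and $j$ edges, and let $t$ be as in~\eqref{eq:packing}.
As $N(tH,K_n)q^{tj}\ge1$, we have $t\aut(H)\le\ee\,n^vq^j$, and hence
\[
\emb(H,F)\,n^{-v}\le\ee v\,\ee^{\eps j}q^j\le(\ee^{2\eps}q)^j.
\]
Multiplying over the components gives~\eqref{eq:critical}.

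Suppose now that $v(I)>\eps n/4$, so that $n<8e(I)/\eps$.
The number $m$ of components of $I$ is at most $e(I)/L$.
A copy of $I$ in $F$ is determined by choosing one vertex in each component, in at most $\binom nm\le\ee^{\eps e(I)}$ ways, and then exploring the components in turn.
The exploration has $e(I)$ positive and at most $e(I)/L$ negative answers.
Thus $N(I,F)\le\ee^{2\eps e(I)}$, and~\eqref{eq:critical} follows from $N(I,K_n)^{-1}\le q^{e(I)}$.

Next, let $I\subseteq F$ be arbitrary.
Let $I_1$ be the union of its critical components, let $I_2$ be the rest, and put $v_i\coloneqq v(I_i)$.
The ratio $(n)_{v_2}/(n-v_1)_{v_2}$ is non-increasing in $n\ge v_1+v_2$, so it is at most
\[
\binom{v_1+v_2}{v_2}\le(1+\eps/2)^{v_1}(1+2/\eps)^{v_2}\le\ee^{\eps e(I_1)}(3/\eps)^{2e(I_2)}.
\]
Therefore $\mu\up I\le\ee^{\eps e(I_1)}(3/\eps)^{2e(I_2)}\mu\up{I_1}\,\mu\up{I_2}$.
A non-critical component with $j$ edges contributes a factor of at most $(\ee^2\Delta q/L)^j/\log^2n$ to the bound~\eqref{eq:mu} for $\mu\up{I_2}$.
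It follows that~\eqref{eq:polymer} applies with $q'\coloneqq\ee^{6\eps}q$ in place of $q$, where $z(H)=\ee^{-2\eps e(H)}$ if $H$ is critical and $z(H)=(9\ee^2\Delta/(\eps^2L))^{e(H)}/\log^2n$ otherwise.
For every $B\subseteq F$ we obtain
\[
\log Z_{q'}(B)\le2|B|\Bigg(\sum_{j\ge L\log\log n}\ee^{-\eps j}+\frac1{\log^2n}\sum_{j\ge1}\Big(\frac{9\ee^2\Delta4^\Delta}{\eps^2L}\Big)^j\Bigg)\le\frac{|B|}{\log^2n}.
\]
By symmetry, the same holds for subsets of any copy of $F$.
We may assume that $q'\le1$.
Since $q\ge n^{-2}$, Lemma~\ref{lem:members} shows that $\mu$ is $(\ee^{7\eps}q,\frac12\log^2n,\theta)$-diffuse with $\theta=O(\log\log n)$.
By Theorem~\ref{thm:main}, a.a.s.\ $F\subseteq G(n,\ee^{9\eps}q)$.
\end{proof}

\begin{corollary}\label{cor:rigid}
Let $\alpha,\gamma>0$ be fixed and $L=L(n)\to\infty$.
Let $F$ have $n$ vertices, $\gamma n$ edges and bounded maximum degree, and put $D(H)\coloneqq\gamma v(H)-e(H)$.
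Suppose that every connected $H\subseteq F$ with $e(H)\ge1$ satisfies $D(H)\ge\alpha\,\partial H$, and also $D(H)\ge\gamma+\alpha$ if $e(H)\le L\log\log n$.
Then $\pE(F)$ is a sharp threshold for $F$.
\end{corollary}

\begin{proof}
We may assume that $L\le\log\log n$.
Since $\pE(F)\ge N(F,K_n)^{-1/(\gamma n)}\ge n^{-1/\gamma}$, a critical subgraph $H$ with $j$ edges satisfies $n^{D(H)/\gamma-1}<L^j\log^2n$, that is,
\[
D(H)<\gamma+\gamma\,\frac{j\log L+2\log\log n}{\log n}.
\]
For large $n$, this forces $j>L\log\log n$, and then $\partial H\le D(H)/\alpha\le j/L$.
Apply Theorem~\ref{thm:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
With $\gamma=d/2$, we have $2D(H)=\sum_{x\in V(H)}(d-\deg_H(x))\ge\partial H$.
If $1\le e(H)\le\frac L2\log\log n$, then $\partial H\ge d+1$ by assumption.
So Corollary~\ref{cor:rigid} applies with $\alpha=1/2$.
\end{proof}

\subsection{Spanning \texorpdfstring{$K_r$}{Kr}-cycles}

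Throughout this subsection, $F=K_{r,s,n}$ with $s\ge2$ and $n$ large, and implicit constants depend only on $r$.
Let $Q_i\coloneqq[ib,ib+r-1]$ be the $i$-th clique, and let $B_i$ consist of its last $b$ vertices.
The sets $B_i$ partition $\ZZ_n$, and the neighbours which precede a vertex of $B_i$ are exactly the earlier vertices of $Q_i$.
So $F$ has $\gamma n$ edges, where $\gamma\coloneqq s+(b-1)/2=(r+s-1)/2$.
We define $D(H)$ as in Corollary~\ref{cor:rigid}.

\begin{lemma}\label{lem:deficiency}
Let $H\subseteq F$ be connected with $e(H)\ge1$.
Then $D(H)\ge0$ and $\partial H=O(D(H))$.
If $v(H)\le n/(2r)$, then $D(H)\ge\gamma+1$.
\end{lemma}

\begin{proof}
Let $Y\coloneqq V(H)$, $m_i\coloneqq|Y\cap B_i|$ and $s_i\coloneqq|Y\cap(Q_i\setminus B_i)|\le s$.
Then $e(F[Y])=\sum_i\big(m_is_i+\binom{m_i}2\big)$, and so
\begin{equation}\label{eq:deficiency}
D(H)=e(F[Y])-e(H)+\sum_im_i\Big(s-s_i+\frac{b-m_i}2\Big).
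\end{equation}
Call $i$ \emph{empty} if $m_i=0$, \emph{full} if $Q_i\subseteq Y$, and \emph{partial} otherwise.
All terms of the sum are non-negative, and a partial index contributes at least $1/2$.
So there are at most $2D(H)$ partial indices.
A full index is never preceded by an empty one.
Hence, unless $Y=\ZZ_n$, every maximal run of full indices is preceded by a partial index.
It follows that there are $O(D(H))$ pairs of consecutive indices which are neither both full nor both empty.
Every edge leaving $Y$ is within distance $O(1)$ of such a pair, so $\partial H=O(D(H))$.

If $v(H)\le n/(2r)$, then $Y$ lies in an arc of length at most $n/2$.
The first non-empty index $i$ along this arc has $s_i=0$, so it contributes $m_i(s+(b-m_i)/2)$ to~\eqref{eq:deficiency}.
This is concave in $m_i$, and if $b\ge2$ it is at least $\gamma+1$ for both $m_i=2$ and $m_i=b$.
So we are done unless $m_i=1$.
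In that case $i$ contributes $\gamma$, and the next non-empty index $i'$ has $s_{i'}\le1<s$ and contributes at least $1$.
\end{proof}

Call two vertices \emph{twins} if they lie in the same cliques $Q_i$.
Each $B_i$ splits into twin classes of sizes $c$ and $b-c$, whose vertices lie in $\lfloor r/b\rfloor+1$ and $\lfloor r/b\rfloor$ cliques, respectively.
Permuting twins shows that $\aut(F)\ge a^n$.

\begin{lemma}\label{lem:emb}
There is $C=C(r)$ such that $\emb(H,F)\le n\,C^{D(H)+1}a^{v(H)}$ for every connected $H\subseteq F$ with $e(H)\ge1$.
\end{lemma}

\begin{proof}
A \emph{chain} is a maximal sequence of consecutive cliques $Q_i$ all of whose edges lie in $H$ (if $H=F$, we cut the cycle anywhere).
A clique which meets $V(H)$ but is not a subgraph of $H$ contains an edge counted by $\partial H$, so there are $O(\partial H)$ such cliques.
Hence there are $O(\partial H+1)$ chains and $O(\partial H)$ vertices of $H$ outside the chains.

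The $Q_i$ are the only $r$-cliques of $F$, and two of them are consecutive exactly when they share $s$ vertices.
So, once the image of one vertex of a chain is known, there are $O(1)$ choices for the sequence of images of its cliques.
Given these, every twin class of the chain, apart from $O(1)$ classes near its ends, is mapped onto a determined twin class of the same size.
Thus a chain of $t$ cliques can be embedded in $O(a^{bt})$ ways.

Now embed $H$ as follows.
Choose the image of one vertex, in $n$ ways.
Whenever we reach a vertex of a chain, embed the whole chain.
Otherwise, follow an edge of $H$ to a new vertex, for which there are $O(1)$ choices.
The numbers $bt$ add up to at most $v(H)$, so the bound follows from Lemma~\ref{lem:deficiency}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
By Lemma~\ref{lem:deficiency} and Corollary~\ref{cor:rigid}, $\pE(F)$ is a sharp threshold.
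Let $q\coloneqq(\ee a/n)^{1/\gamma}$.
Since $N(F,K_n)\le n!/a^n$, we have $\pE(F)\ge(1-o(1))q$.
Conversely, Lemma~\ref{lem:emb} gives
\[
\emb(H,F)(\ee/n)^{v(H)}\le Cn\,(Cq)^{D(H)}q^{e(H)}
\]
for connected $H\subseteq F$.
The factor $Cn(Cq)^{D(H)}$ is at most $1$ if $v(H)\le n/(2r)$, and at most $Cn=\ee^{o(e(H))}$ otherwise.
By~\eqref{eq:mu}, every $I\subseteq F$ satisfies $N(I,K_n)^{-1}\le\mu\up I\le((1+o(1))q)^{e(I)}$.
Hence $\pE(F)\le(1+o(1))q$.
\end{proof}

\subsection{Factors}\label{sec:factors}

Fix $H$ with $h$ vertices, put $\gamma\coloneqq m_1(H)$ and $\ell\coloneqq\ell(H)$, and let $F$ be the $H$-factor on $n$ vertices.
In view of~\cite{GM}, we assume that $\ell<\infty$.
In this subsection subgraphs may have isolated vertices, and $c,C>0$ denote constants which depend only on $H$ and may change from line to line.

Every non-empty $J\subseteq H$ satisfies $\gamma(v(J)-1)-e(J)\ge0$, and we call $J$ \emph{tight} if equality holds.
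Single vertices are tight, and tight subgraphs are connected and induced.
The left-hand side is a modular function of $J$, so the union and the intersection of two tight subgraphs with a common vertex are tight.
Write $p=\omega n^{-1/\gamma}$, where $\omega$ will be a constant multiple of $(\log n)^{1/\ell}$.
Then $\lambda(J)=\omega^{e(J)}$ if $J$ is tight, and $\lambda(J)\ge n^c\omega^{e(J)}$ otherwise.

The lower bound in Theorem~\ref{thm:factors} follows from Lemma~\ref{lem:uncovered}, applied with $\omega=c(\log n)^{1/\ell}$ to the tight subgraphs with between $1$ and $\ell$ edges.
For the upper bound, let $\omega\coloneqq C_0(\log n)^{1/\ell}$, where $C_0$ is chosen last, and let $n$ be large.
The uniform measure is not diffuse enough if $H$ has tight subgraphs with fewer than $\ell$ edges.
We therefore embed these first, in a separate random graph.

Let $H_0$ be the spanning subgraph of $H$ formed by all tight subgraphs with fewer than $\ell$ edges.
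Its components are tight, and we call them \emph{pieces}.
By the minimality of $\ell$, some piece is a single vertex.
The edges of $H$ outside $H_0$ are called \emph{outer}; every tight subgraph containing an outer edge has at least $\ell$ edges.
We use the same terms in $F$.
Call a graph $W$ on $[n]$ \emph{good} if, for each piece $P$ of $H$ with $e(P)\ge1$, there is a set $\cP_P$ of embeddings of $P$ into $W$ such that
\begin{itemize}
\item[(P1)] every set of $n/h$ vertices contains the images of at least $cn\lambda(P)$ members of $\cP_P$, and
\item[(P2)] for each tight $P'\subseteq P$, at most $C\lambda(P)/\lambda(P')$ members of $\cP_P$ extend any given map on $V(P')$.
\end{itemize}

\begin{claim}\label{cl:good}
The graph $W\sim G(n,p)$ is good with probability at least $0.9$.
\end{claim}

\begin{proof}
Every $J\subseteq P$ with an edge has $n^{v(J)}p^{e(J)}\ge n\omega$.
By Janson's inequality (see~\cite[Chapter~2]{JLR}), a fixed set of $n/h$ vertices contains at least $2cn\lambda(P)$ embeddings of $P$ with probability $1-\ee^{-\Omega(n\omega)}$.
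So a.a.s.\ this holds for all such sets.

Two embeddings which agree on a tight $P'$ intersect in a copy of some $J$ with $P'\subseteq J\subseteq P$, and $\lambda(J)\ge\omega^{e(J)}\ge\lambda(P')$.
Hence the expected number of ordered pairs of such embeddings is $O(n\lambda(P)^2/\lambda(P'))$.
Discard every embedding which, for some tight $P'$, is one of more than $C\lambda(P)/\lambda(P')$ embeddings with the same restriction to $V(P')$.
In expectation we discard $O(n\lambda(P)/C)$ embeddings.
For large $C$, Markov's inequality shows that, with probability at least $0.95$, we discard at most $cn\lambda(P)$ for every $P$.
\end{proof}

For each good $W$, fix the sets $\cP_P$ and define a random bijection $\sigma\colon V(F)\to[n]$ as follows.
Go through the pieces of $F$ which have an edge, and map each of them by a uniformly random member of the relevant $\cP_P$ which avoids all vertices used so far.
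At least $n/h$ vertices remain unused throughout.
Finally, map the single-vertex pieces to the unused vertices by a uniformly random bijection.
By (P1), for every set $\cB$ of pieces of $F$ and every map $\psi$ on their vertices,
\begin{equation}\label{eq:greedy}
\PP[\sigma\text{ extends }\psi\mid W]\le\prod_{P\in\cB}\frac{C}{n\lambda(P)},
\end{equation}
and the probability is $0$ unless $\psi$ maps each piece with an edge by a member of $\cP_P$.
Let $S$ be the image of the outer edges of $F$ under $\sigma$.
Then $W\cup S$ contains an $H$-factor.

If an outer edge $f$ of $H$ lies in some tight subgraph, let $\Gamma_f$ be the intersection of all tight subgraphs containing it.
Call a graph \emph{$M$-sparse} if, for each such $f$, at most $M$ embeddings of $\Gamma_f$ into it extend any given map on the ends of $f$.

\begin{claim}\label{cl:sparse}
There is $M=M(H)$ such that the probability that $W$ is good and $W\cup S$ is not $M$-sparse is $o(1)$.
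\end{claim}

\begin{proof}
We first show that every graph $I\subseteq K_n$ of bounded size satisfies
\begin{equation}\label{eq:local}
\PP[W\text{ is good and }I\subseteq W\cup S]=O(p^{e(I)}).
\end{equation}
Let $\cB$ be the set of pieces of $F$ whose images meet $V(I)$, let $V$ be their vertex set, and let $\psi\coloneqq\sigma|_V$.
Let $I'$ consist of the edges of $I$ in $\psi(F[V])$.
For the event in~\eqref{eq:local} to hold, $W$ must contain the images of the pieces in $\cB$ and the edges of $I\setminus I'$.
By~\eqref{eq:greedy}, each possible pair $(\cB,\psi)$ therefore contributes $O(n^{-|V|}p^{e(I)-e(I')})$.
Now let $\tau\colon V(F)\to[n]$ be a uniformly random bijection.
For distinct pairs $(\cB,\psi)$, the events that $\tau$ extends $\psi$ are disjoint, and each has probability at least $n^{-|V|}$.
So the sum of $n^{-|V|}$ over the pairs which give a fixed $I'$ is at most $\PP[I'\subseteq\tau(F)]$.
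By~\eqref{eq:mu}, this is $O(\prod_Jn^{1-v(J)})$, where $J$ ranges over the components of $I'$.
Each $J$ is isomorphic to a subgraph of $H$, so $\lambda(J)\ge1$ and the product is at most $p^{e(I')}$.
This proves~\eqref{eq:local}.

Let $t=t(H)$ be large, and suppose that more than $M$ embeddings of $\Gamma_f$ agree on the ends of $f$, where $M$ is large in terms of $t$.
Apply the sunflower lemma of Erd\H os and Rado to these maps, viewed as sets of ordered pairs.
We obtain $t(h^2+1)$ of them which agree on some set $R$ with $f\subseteq R\subsetneq V(\Gamma_f)$, and which differ pairwise at every vertex outside $R$.
Among these we can greedily find $t$ whose images are pairwise disjoint outside the image of $R$.
By~\eqref{eq:local}, the expected number of such configurations is
\[
O\Big(n^{|R|}\big(\lambda(\Gamma_f)/\lambda(\Gamma_f[R])\big)^t\Big).
\]
The graph $\Gamma_f[R]$ is not tight, by the minimality of $\Gamma_f$.
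So the ratio is at most $n^{-c}$, and the expectation is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factors}]
By Claims~\ref{cl:good} and~\ref{cl:sparse}, with probability at least $0.8$ the graph $W$ is good and $\PP[W\cup S\text{ is $M$-sparse}\mid W]\ge1/2$.
Fix such a graph $W$.
Let $\mu$ be the law of $S$ conditioned on $W\cup S$ being $M$-sparse, and let $\cF$ be its support.
Choose $\theta=\theta(H)\ge1$ with $\ee^\theta>(M+1)e(H)$, and let $A$ be a $\theta$-core.
Then $A$ has maximum degree at most $2h$.
Any $(M+1)e(H)$ edges of $A$ lie in a common member of $\cF$, so $W\cup A$ is $M$-sparse.

A \emph{cluster} is a connected subgraph $\Gamma\subseteq F$ consisting of some whole pieces and at least one outer edge.
It lies in one copy of $H$, so there are at most $Cn$ clusters.
Let $N_A(\Gamma)$ count the injections $V(\Gamma)\to[n]$ which map the outer edges of $\Gamma$ into $A$, and which map each piece with an edge by a member of $\cP_P$.
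We claim that
\begin{equation}\label{eq:cluster}
N_A(\Gamma)\le C|A|\lambda(\Gamma)/\omega^\ell.
\end{equation}
Pick an outer edge $f$ of $\Gamma$ and choose its image, in at most $2|A|$ ways.
A new piece $P$ can be reached along an outer edge in at most $2h$ ways, and by (P2) it can be embedded in at most $C\omega^{e(P)}$ ways once the image of one of its vertices is known.
So $N_A(\Gamma)\le C|A|\omega^{e(\Gamma)}$, which gives~\eqref{eq:cluster} if $\Gamma$ is not tight.

If $\Gamma$ is tight, then $\Gamma_f\subseteq\Gamma$, and by sparseness there are at most $M$ ways to extend the image of $f$ to $\Gamma_f$.
If a piece $P$ meets $\Gamma_f$, then $P\cap\Gamma_f$ is tight, so (P2) leaves at most $C\omega^{e(P)-e(P\cap\Gamma_f)}$ choices for $P$.
We embed the remaining pieces as before.
Altogether $N_A(\Gamma)\le C|A|\omega^{e(\Gamma)-e(\Gamma_f)}$, and~\eqref{eq:cluster} follows because $e(\Gamma_f)\ge\ell$.

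Any set $J$ of outer edges of $F$, together with the pieces which it meets, splits into vertex-disjoint clusters.
By~\eqref{eq:greedy}, $\PP[\sigma(J)\subseteq A]\,p^{-|J|}$ is at most the product of $CN_A(\Gamma)/(n\lambda(\Gamma))$ over these clusters.
Summing over $J$ and using~\eqref{eq:cluster}, we get
\[
\sum_{I\subseteq A}\PP[I\subseteq S]\,p^{-|I|}\le\prod_\Gamma\Big(1+\frac{C|A|}{n\omega^\ell}\Big)\le\exp(C|A|/\omega^\ell).
\]
Conditioning on sparseness at most doubles the terms with $I\ne\varnothing$, and $1+2(\ee^y-1)\le\ee^{2y}$.
Hence $\mu$ is $(p,cC_0^\ell\log n,\theta)$-diffuse.
The members of $\cF$ have at most $hn$ edges.
For large $C_0$, Theorem~\ref{thm:main} shows that an independent copy of $G(n,\ee^2p)$ a.a.s.\ contains one of them.
Thus $G(n,(1+\ee^2)p)$ contains an $H$-factor with probability at least $3/4$.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

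\subsection{Arbitrary graphs of bounded degree}

We have not determined the order of $p_c(F)$ for every graph $F$ of bounded degree.
The bounds in~\eqref{eq:bounded} differ by a factor of at most $(\log(2k))^{1/e(H)}$ up to a constant, where $H$ attains the second maximum.
Theorem~\ref{thm:factors} shows that the truth may lie at either end or strictly in between.
For example, let $H'$ be obtained from $K_4$ by adding a vertex of degree~$2$.
The threshold for an $H'$-factor is of order $n^{-1/2}(\log n)^{1/8}$, whereas~\eqref{eq:bounded} places it between $n^{-1/2}$ and $n^{-1/2}(\log n)^{1/6}$.
Extending Section~\ref{sec:factors} to all $F$ would require handling pieces of unbounded size.
A natural first question is whether $p_c(F)=O(\pE(F))$ for all graphs of bounded degree on at most $n/2$ vertices.

\subsection{Constants in the logarithmic regime}

When $K$ is of order $\log k$, Theorem~\ref{thm:main} loses a constant factor.
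In particular, it does not recover the sharp thresholds of~\cite{Ri22,BHKMP}, and we do not obtain the leading constant in Theorem~\ref{thm:factors}.
It would be interesting to find a version of the theorem which is asymptotically exact in this range as well.

\appendix

\section{Proofs of Lemmas~\ref{lem:members} and~\ref{lem:uncovered}}

\begin{proof}[Proof of Lemma~\ref{lem:members}]
Put $\eta\coloneqq\ee^{-\theta}\le1/4$, and let $A$ be a $\theta$-core, witnessed by $S'$.
Consider a non-empty $T\subseteq A$.
By Markov's inequality, with probability at least $1/2$ we have $|T\setminus S'|\le2\eta|T|$.
In that case $I\coloneqq T\cap S'$ is non-empty and $J\coloneqq T\setminus S'$ satisfies $|J|\le4\eta|I|$.
Since $\mu\up T\le\mu\up I$,
\[
Z_{\ee^\eps q}(A)-1\le2\,\EE\sum_{\varnothing\ne I\subseteq A\cap S'}\mu\up I\,(\ee^\eps q)^{-|I|}\sum_{J\subseteq A,\ |J|\le4\eta|I|}q^{-|J|}.
\]
As $|A|\le2k$, the inner sum is at most $(1+2k/q)^{4\eta|I|}\le(3k/q)^{4\eta|I|}=\ee^{\eps|I|}$.
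Therefore
\[
Z_{\ee^\eps q}(A)\le1+2\,\EE\big[Z_q(A\cap S')-1\big]\le1+2(\ee^{|A|/K}-1)\le\ee^{2|A|/K}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uncovered}]
Let $Y$ be the number of uncovered vertices, and let $m\le\log\log n+1$ be the largest order of a member of $\cH$.
A vertex lies in at most $v(H)n^{v(H)-1}$ copies of $H$ in $K_n$.
So Harris's inequality gives
\[
\EE Y\ge n\exp\Big(-2\sum_{H\in\cH}v(H)\lambda(H)\Big)\ge n^{4/5}.
\]
Adding an edge changes $Y$ by at most $m$ times the number of new copies of members of $\cH$.
By the Efron--Stein inequality,
\[
\operatorname{Var}Y\le m^2\sum_{H_1,H_2}e(H_1\cap H_2)\,p^{e(H_1\cup H_2)},
\]
where $H_1$ and $H_2$ range over the copies of members of $\cH$ in $K_n$.
There are $O((m+1)^m)=n^{o(1)}$ ways in which two such copies can overlap.
If their intersection $J$ contains an edge, then $n^{v(J)}p^{e(J)}\ge n^{9/10}$, since this holds for each component of $J$.
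Each type of overlap thus contributes at most
\[
m^4\,\frac{n^2\lambda(H_1)\lambda(H_2)}{n^{v(J)}p^{e(J)}}\le n^{11/10+o(1)}.
\]
Hence $\operatorname{Var}Y=o((\EE Y)^2)$, and a.a.s.\ $Y>0$ by Chebyshev's inequality.
\end{proof}

\end{document}
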